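\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\fF}{{\mathfrak F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Nm}{\operatorname{N}}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{Unramified Solvable Extensions of Cyclic Number Fields}
\author{Claude}
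\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Fr\"ohlich \cite{Fr} proved that every finite group $G$ is the Galois group of an unramified extension of some number field. A folklore conjecture says that a quadratic field always suffices (see \cite{KNS,Koe}). Uchida \cite{U} and Yamamoto \cite{Y} verified it for alternating groups, and Smith's work \cite{Sm} covers the abelian $2$-groups. Lemmermeyer \cite{Le} found the quadratic fields having an unramified extension, normal over $\Q$, whose group is quaternion or dihedral of order $8$. Counting results for these and related groups were obtained by Alberts and Klys \cite{AK,Kl}. If an unramified $G$-extension of a quadratic field is normal over $\Q$, its group over $\Q$ is generated by involutions outside $G$. Boston and Leedham-Green \cite{BL} showed that many $2$-groups $G$ have no such overgroup, so extensions that are not normal over $\Q$ must be admitted.

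For general solvable groups only base fields of larger degree have been available. Nomura \cite{No} realized every $p$-group over an elementary abelian field. Kim \cite{Kim} realized every solvable group $G$ over a field whose degree is the exponent of $G$ (see also \cite{KK}). K\"onig \cite{Koe} improved this for several classes of groups, nilpotent groups in particular. These bounds tend to infinity already on the class of $2$-groups.

In this article we remove the dependence on the exponent. Suppose that $G$ has a normal series whose factors are a $p_1$-group, \dots, a $p_r$-group. We will show that \emph{every number field has infinitely many cyclic extensions of degree $p_1\cdots p_r$ which admit an everywhere unramified $G$-extension} (Theorem \ref{T2}). Thus the degree can be bounded in terms of the prime divisors of $|G|$ and the Fitting length alone, and it can be taken squarefree for supersolvable groups. We also prove the conjecture on quadratic fields for all $2$-groups, and more generally for all split extensions by a $2$-group of a group that has a tame realization over $\Q$ with inertia groups of order at most $2$ (Theorem \ref{T3}). In each case we obtain $X^{1-o(1)}$ base fields of conductor at most $X$. The full conjecture remains open: our method needs $p$ to divide the degree in order to build a $p$-layer, and it says nothing about the $3$-rank of quadratic class groups.

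These results rest on a version of Shafarevich's embedding theorem \cite[IX.6]{NSW} with prescribed inertia (Theorem \ref{T1}). A solvable embedding problem with nilpotent kernel, the Galois action being arbitrary, can be solved so that the new inertia groups are generated by any given elements of the kernel. Shafarevich's method adds ramification at each central step and does not allow this choice. Demeio's recent solution of the Grunwald problem for solvable groups \cite{De} controls finitely many places, whereas we have to control all of them.

Several ideas in the proof are borrowed. We use Koch's presentations of Galois groups \cite{Ko} and the Magnus coefficients of Frobenius elements, that is, arithmetic Milnor invariants \cite{Mo}. Our use of Ramsey's theorem is a variant of Shafarevich's shrinking. Taking iterated differences over grids of primes is Smith's idea \cite{Sm}, which is also used in \cite{De}. Equation \eqref{Erec} below is a relative of the higher R\'edei reciprocity law of Koymans and Pagano \cite{KP}. Wreath products with $C_2$ were applied to the conjecture in \cite{KNS}.

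\section{Preliminaries}

We write $G_k$ for the absolute Galois group of $k$, $[n]$ for $\{1,\dots,n\}$, $\E$ for the mean over a finite set, and $C^nB$ for the (closed) lower central series of a group $B=C^1B$. Homomorphisms and cocycles are continuous.

Fix an integer $e\ge2$ and a finite Galois extension $K/k$ of number fields such that $K$ contains a primitive $e$-th root of unity $\zeta$. Put $\Gamma=\Gal(K/k)$ and define $\omega:\Gamma\to(\Z/e)^\times$ by $\gamma\zeta=\zeta^{\omega(\gamma)}$. On a $(\Z/e)[\Gamma]$-module we put $\Tr=\sum_\gamma\omega(\gamma)^{-1}\gamma$. Let $\cC$ be the class of finite nilpotent groups whose order divides a power of $e$. A pro-$\cC$ group is thus a direct product of pro-$p$ groups with $p\mid e$.

\subsection*{Words}
Let $T$ be a finite set, whose elements we call \emph{positions}. Let $\fF_T$ be the free pro-$\cC$ group on the letters $x_{i,\gamma}$ ($i\in T$, $\gamma\in\Gamma$), with the action $\delta x_{i,\gamma}=x_{i,\delta\gamma}$. We abbreviate $x_i=x_{i,1}$. For $V\subseteq T$, let $w\mapsto w|_V$ be the retraction onto $\fF_V$ that kills the other letters.

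The Magnus expansion $x_{i,\gamma}\mapsto1+X_{i,\gamma}$ embeds $\fF_T$ in a ring of noncommutative power series over $\prod_{p\mid e}\Z_p$. A word lies in $C^n\fF_T$ if and only if its expansion is $1$ modulo terms of degree $\ge n$. The term of degree $n$ then identifies $C^n\fF_T/C^{n+1}\fF_T$ with the degree $n$ part of the free Lie algebra (see \cite{La}).

Reducing modulo $e$ and modulo all monomials in which a position is repeated, we obtain a finite ring
$$A_T=\bigoplus_{V\subseteq T}M_V.$$
Here $M_V$ is spanned by the monomials in which exactly the positions of $V$ occur. Let $m_V(w)\in M_V$ be the component of the expansion of $w$, and let $L_V\subseteq M_V$ be the span of the Lie brackets. The left-normed brackets beginning with a fixed position form a basis of $L_V$, since each contains just one monomial beginning with that position.

Suppose that $g:\fF_T\to N$ is a homomorphism to a finite group of class $\le n$ and exponent dividing $e$. For $|V|=n$ we then have a homomorphism $g^*:L_V\to C^nN$ that sends each bracket in the $X_{i,\gamma}$ to the corresponding commutator in the $g(x_{i,\gamma})$.

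The first lemma is a familiar decomposition going back to Higman.

\begin{lemma}\label{L1}
Let $T$ be partitioned into blocks, and let $U,V$ run through the nonempty unions of blocks, totally ordered in a way that refines inclusion. For $w\in\fF_T$ there are $w_V\in\fF_V$ such that $w|_U=\prod_{V\subseteq U}w_V$ for all $U$, and such that every monomial of $w_V-1$ involves every block of $V$. In particular $w_V\in C^j\fF_T$ if $V$ consists of $j$ blocks.
\end{lemma}

\begin{proof}
The formula for $w|_V$ defines $w_V$ recursively. Restrict this formula to $U\subsetneq V$ and compare it with the formula for $w|_U$. By induction we get $w_V|_U=1$. So the expansion of $w_V$ becomes $1$ when the variables of any one block are set to $0$.
\end{proof}

\begin{lemma}\label{L2}
Suppose that $m_V(w)=m_V(w')$ for all $|V|<n$. Then $m_V(w')-m_V(w)\in L_V$ for $|V|=n$. If moreover $g$ is as above and $g(w|_V)=g(w'|_V)$ for all $|V|<n$, then
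$$g(w')=g(w)\prod_{|V|=n}g^*\big(m_V(w')-m_V(w)\big).$$
\end{lemma}

\begin{proof}
Put $z=w^{-1}w'$. Then $m_V(z)=0$ for $0<|V|<n$, and $m_V(z)=m_V(w')-m_V(w)$ for $|V|=n$. Apply Lemma \ref{L1} to $z$, with blocks of one element. The image of $z_V$ in $A_T$ is $1+m_V(z_V)$. By induction on $|V|$ we find $m_V(z_V)=m_V(z)$ for $0<|V|\le n$. For $|V|=n$, the term of degree $n$ of $z_V\in C^n\fF_T$ is a Lie element in which each position of $V$ occurs once. Hence $m_V(z)\in L_V$ and $g(z_V)=g^*(m_V(z))$.

Under the second hypothesis, induction gives $g(z_V)=1$ for $|V|<n$. The same holds for $|V|>n$ because $N$ has class $\le n$.
\end{proof}

For a set $W$ of at least two positions put
$$\cT_W=\Big\{(\ell_i)\in\prod_{i\in W}L_{W-i}\ :\ \Tr\sum_{i\in W}[X_{i,1},\ell_i]=0\Big\}.$$
The next lemma is an equivariant form of the cyclic symmetry of Milnor invariants.

\begin{lemma}\label{L3}
For each $i\in W$ the projection $\cT_W\to L_{W-i}$ is bijective.
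\end{lemma}

\begin{proof}
The defining relation says that $\Theta=\Tr\sum_jX_{j,1}\ell_j$ is unchanged when the first letter of each monomial is moved to the end. If $\ell_i=0$, no monomial of $\Theta$ begins with the position $i$, and so $\Theta=0$. Looking at the monomials that begin with $X_{j,1}$ we get $\ell_j=0$. This proves injectivity.

Let $\ell\in L_{W-i}$ be a bracket. Repeated use of the identity $[[b_1,b_2],z]=[b_1,[b_2,z]]-[b_2,[b_1,z]]$ writes $[\ell,X_{i,1}]$ as a sum of terms $[X_{j,\delta},\ell']$ with $j\ne i$ and $\ell'\in L_{W-j}$. Since $\Tr[X_{j,\delta},\ell']=\Tr[X_{j,1},\omega(\delta)\delta^{-1}\ell']$, surjectivity follows.
\end{proof}

\subsection*{Box norms}
Let $H$ be a complex function on a product $\prod_{i\in W}P_i$ of finite sets. For two points $a^0,a^1$ and $\eps\in\{0,1\}^W$ put $a^\eps=(a_i^{\eps_i})_i$. Let $H^\eps$ be $H$ or $\overline H$ according as $|\eps|=\sum\eps_i$ is even or odd. The box norm of Gowers is defined by
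$$\|H\|^{2^{|W|}}=\E_{a^0,a^1}\prod_\eps H^\eps(a^\eps).$$
Suppose that $H'$ is a product of functions of absolute value $\le1$, each independent of at least one coordinate. One application of the Cauchy--Schwarz inequality for each coordinate gives
\begin{equation}\label{Ebox}
|\E\,HH'|\le\|H\|
\end{equation}
(see \cite[App.~B]{GT}).

\subsection*{Galois groups with restricted ramification}
Let $S$ be a finite set of places of $k$ containing the infinite places, the divisors of $e$ and the primes ramified in $K$. We take it so large that the ring $\OO_{K,S}$ of $S$-integers of $K$ is principal. Fix decomposition groups $D_v\subset G_k$ for $v\in S$, and lifts $\tilde\gamma\in G_k$ of the $\gamma\in\Gamma$ with $\tilde1=1$. A prime of $k$ is \emph{admissible} if it is not in $S$ and splits completely in $K$.

Let $P$ be a finite set of admissible primes. Let $\Omega_P$ be the maximal pro-$\cC$ extension of $K$ that is unramified outside $P$ and in which the places above $S$ split completely. Put $\cG_P=\Gal(\Omega_P/k)$ and $\cN_P=\Gal(\Omega_P/K)$.

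For $\p\in P$ choose a place of $\bar k$ above $\p$. In its decomposition group choose a Frobenius element $\tau_\p$, and an inertia element $\sigma_\p$ that generates tame inertia and multiplies the $e$-th roots of a uniformizer by $\zeta$. The maximal pro-$\cC$ quotient of the decomposition group is generated by $\sigma_\p,\tau_\p$ with the single relation $\tau_\p\sigma_\p\tau_\p^{-1}=\sigma_\p^{\Nm\p}$, and $\Nm\p\equiv1\bmod e$. Define
$$\theta:\fF_P\to\cN_P,\qquad x_{\p,\gamma}\mapsto\tilde\gamma\sigma_\p\tilde\gamma^{-1}.$$
Since $\OO_{K,S}$ is principal, $\theta$ is onto on abelianizations, hence onto. Choose words $y_\p\in\fF_P$ with $\theta(y_\p)=\tau_\p$.

\begin{prop}\label{P1}
There is a family $R$ of $s$ words in $\fF_P$, where $s$ depends only on $K/k$ and $S$, with the following properties. Let $B\in\cC$ be a group with $\Gamma$-action, and let $f:\fF_P\to B$ be an equivariant homomorphism with $f(x_\p)^e=1$ for all $\p\in P$.
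\begin{enumerate}
\item[(a)] If $f$ kills $R$ and all commutators $[x_\p,y_\p]$, then there is a cocycle $z:\cG_P\to B$ with $z\circ\theta=f$ which is trivial on $D_v$ for all $v\in S$.
\item[(b)] Let $Z$ be a $\Gamma$-stable central subgroup of $B$ of exponent dividing $e$, written additively. If $Z$ contains $f(R)$ and all $f([x_\p,y_\p])$, then
$$\Tr\sum_{\p\in P}f([x_\p,y_\p])=0.$$
\end{enumerate}
\end{prop}

\begin{proof}
Choose words $u_{\gamma,\delta}$ with $\tilde\gamma\tilde\delta=\theta(u_{\gamma,\delta})\widetilde{\gamma\delta}$ in $\cG_P$. Let $\alpha_\gamma$ be the endomorphism $x_{\p,\delta}\mapsto u_{\gamma,\delta}x_{\p,\gamma\delta}u_{\gamma,\delta}^{-1}$ of $\fF_P$. It lifts conjugation by $\tilde\gamma$. Put $y_{\p,\gamma}=\alpha_\gamma(y_\p)$. Let $R_0$ be the closed normal subgroup generated by the local relators $y_{\p,\gamma}x_{\p,\gamma}y_{\p,\gamma}^{-1}x_{\p,\gamma}^{-\Nm\p}$, and let $R_1=\ker\theta\supseteq R_0$.

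We claim that $R_1/R_0$ is normally generated by $s_0$ elements, where $s_0$ is the number of generators of $\OO_{K,S}^\times$ (compare \cite[Ch.~11]{Ko}). It suffices to show that every finite quotient $A$ of $R_1/R_0R_1^e[R_1,\fF_P]$ is generated by $s_0$ elements. Such an $A$ is the kernel of a central extension $\widetilde\cN\to\cN_P$, where $\widetilde\cN$ is a quotient of $\fF_P/R_0$.

At each place $w$ of $K$ the map $G_K\to\cN_P$ has a local lift $h_w$ to $\widetilde\cN$. We take $h_w$ trivial above $S$, unramified outside $P$, and given by $x_{\p,\gamma}$ and $y_{\p,\gamma}$ above $P$. Since $\zeta\in K$, the Brauer--Hasse--Noether theorem yields a global lift $h$. By local class field theory, the $A$-valued characters $hh_w^{-1}$ define a homomorphism
$$\lambda:\ \prod_{w\mid S}K_w^\times\times\prod_{w\nmid S}\OO_w^\times\longrightarrow A.$$
The quotient of the left side by $\OO_{K,S}^\times$ is the id\`ele class group. So $\lambda$ comes from a global character modulo $A'=\lambda(\OO_{K,S}^\times)$. Dividing $h$ by this character, we get a lift to $\widetilde\cN/A'$ that is trivial above $S$ and agrees with $h_w$ on all inertia groups. This lift factors through $\cN_P$. It gives a section whose image contains the classes of all the $x_{\p,\gamma}$. Hence $A=A'$, and the claim follows.

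The image of $D_v$ in $\cG_P$ has at most $|\Gamma|$ elements. Write each of them in the form $\theta(u)\tilde\gamma$. Let $R$ consist of these words $u$ for all $v\in S$, of the $u_{\gamma,\delta}$, and of $s_0$ normal generators of $R_1$ modulo $R_0$. Adding trivial words, we may take $s=|S||\Gamma|+|\Gamma|^2+s_0$.

(a) Since $f$ kills the $u_{\gamma,\delta}$, we have $f\alpha_\gamma=\gamma f$. So $f$ kills $R_0$, and then $R_1$. Write $f=\bar f\theta$. Then $\bar f(\tilde\gamma\nu\tilde\gamma^{-1})=\gamma\bar f(\nu)$ for $\nu\in\cN_P$, and $z(\nu\tilde\gamma)=\bar f(\nu)$ is the required cocycle.

(b) Applying (a) to $B/Z$ we get a homomorphism $G_K\to B/Z$. The obstruction to lifting it to $B$ lies in $H^2(K,Z)$ and is locally trivial outside $P$. Use $\zeta$ to identify $\Z/e$ with the $e$-th roots of unity. At the chosen place above $\p$, the local invariant is then obtained by evaluating the tame relator on lifts of the images of $\sigma_\p$ and $\tau_\p$. This holds up to a sign independent of $\p$, by the formula for the tame Hilbert symbol. The invariant is therefore $\pm f([x_\p,y_\p])$.

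At the conjugate place under $\gamma$, the elements $\tilde\gamma\sigma_\p\tilde\gamma^{-1}$ and $\tilde\gamma\tau_\p\tilde\gamma^{-1}$ map to the classes of $\gamma f(x_\p)$ and $\gamma f(y_\p)$. The first of them multiplies $e$-th roots of a uniformizer by $\zeta^{\omega(\gamma)}$. So the invariant there is $\pm\omega(\gamma)^{-1}\gamma f([x_\p,y_\p])$. The sum of all invariants is $0$.
\end{proof}

\section{Construction of Extensions with Prescribed Inertia}

By Prop.~\ref{P1}(a) we must find primes for which the words in $R$ and the relevant $y_\p$ become trivial when the $x_\p$ are replaced by prescribed group elements. Chebotarev's theorem controls only the part of $y_\p$ that involves primes chosen before $\p$. It does not control the terms in which $\p$ itself occurs. But these terms depend on fewer primes than the others of the same degree, and this will suffice.

Fix $c\ge1$ and put $h=c+2$ and $u=e\,(c+1)!$. Let $P$ be a disjoint union of sets $P_1,\dots,P_h$ of admissible primes, called \emph{tiers}. Put $P_{<j}=P_1\cup\dots\cup P_{j-1}$. Let $\Phi_j$ be the finite quotient of $\fF_{P_{<j}}$ given by the Magnus expansion modulo $e$ and modulo terms of degree $>c$.

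The tiers, together with choices of $\sigma_\p,\tau_\p,y_\p$ and $R$, form a \emph{system} if the following holds for each $j\ge2$: as $\p$ runs through $P_j$, the word $y_\p|_{P_{<j}}$ represents every element of $\Phi_j$ equally often. The \emph{size} of the system is $\min|P_j|$.

\begin{lemma}\label{L4}
There are systems of arbitrarily large size. Moreover, we can keep $P_1,\dots,P_{h-1}$ fixed and as large as we please and, for every large $Y$, let $P_h$ consist of $\gg Y/\log Y$ primes of norm at most $Y$.
\end{lemma}

\begin{proof}
Take $P_1$ arbitrarily, and suppose that $P_{<j}$ and its elements $\sigma_\p$ have been chosen. Each fibre of $\fF_{P_{<j}}\to\Phi_j$ has nonempty open image in $\cG_{P_{<j}}$. By Chebotarev's theorem there are $\gg Y/\log Y$ admissible primes $\p$ of norm $\le Y$ for which, at a suitable place above $\p$, the element $\tau_\p$ maps to $\theta(w_\p)$ with $w_\p$ in this fibre. Choose disjoint sets of such primes for the different fibres, all of the same cardinality $\gg Y/\log Y$, and let $P_j$ be their union.

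When all tiers have been chosen, the kernel of $\cN_P\to\cN_{P_{<j}}$ is normally generated by the inertia groups above $P\setminus P_{<j}$. So it is the image of the kernel of the retraction $\fF_P\to\fF_{P_{<j}}$. We can therefore choose $y_\p$ with $y_\p|_{P_{<j}}=w_\p$ for $\p\in P_j$.
\end{proof}

Let $N$ be a finite nilpotent group with $\Gamma$-action and of exponent dividing $e$. Let $(g_\alpha)_{\alpha\in I}$ be a finite family in $N$. For $n\ge0$ consider the set of positions
$$T=T_n(I)=I\times[h]\times[u^n].$$
The position $i=(\alpha,j,l)$ has \emph{colour} $\alpha$ and \emph{tier} $j(i)=j$. Let $g:\fF_T\to N$ be the equivariant homomorphism that sends $x_i$ to $g_\alpha$ when $i$ has colour $\alpha$.

A \emph{point} is an element $a\in\prod_{i\in T}P_{j(i)}$. For $V\subseteq T$ write $a_V=(a_i)_{i\in V}$. If $a_V$ has distinct entries and $w\in\fF_P$, let $w[a_V]\in\fF_V$ be obtained from $w$ by replacing $x_{a_i,\gamma}$ with $x_{i,\gamma}$ for $i\in V$ and killing all other letters. For a point with distinct entries put
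$$\eta_i(a)=g(y_{a_i}[a]).$$
We call such a point \emph{good} if $g(w[a])=1$ for all $w\in R$ and $\eta_i(a)=1$ for all $i\in T$.

\begin{prop}\label{P2}
Suppose that $N$ has class $\le n$, where $0\le n\le c$. Then there is a $\delta>0$ such that, in every system of sufficiently large size, the proportion of good points for $T_n(I)$ is at least $\delta$.
\end{prop}

Below, $o(1)$ denotes a quantity that tends to $0$, uniformly in the system, as the size tends to infinity. The points with a repeated entry have proportion $o(1)$, which settles the case $n=0$.

We argue by induction on $n$, for all $N$ and $I$ at once. Let $n\ge1$. We may assume that $N$ is generated by the $\gamma g_\alpha$. Put $Z=C^nN$, a central subgroup.

\subsection*{The global conditions}
We first show that a proportion $\ge\delta_1>0$ of all points have distinct entries and satisfy
\begin{enumerate}
\item[(i)] $g(w[a])=1$ for all $w\in R$;
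\item[(ii)] $\eta_i(a)\in Z$ for all $i\in T$;
\item[(iii)] for each $\alpha\in I$, the product of the $\eta_i(a)$ over the positions of colour $\alpha$ is $1$.
\end{enumerate}

Let $M$ be a large integer. Let $N'$ be the product of copies of $N/Z$ indexed by the subsets $U\subseteq[M]$. For $(\alpha,m)\in I\times[M]$ let $g'_{\alpha,m}\in N'$ have $U$-component $g_\alpha Z$ if $m\in U$, and $1$ otherwise. The induction hypothesis applies to $N'$ and $T'=T_{n-1}(I\times[M])$. Let $a$ be a good point for these data.

Divide $T'$ into $M$ blocks according to the value of $m$, and let $T_U$ be the union of the blocks with $m\in U$. Let $g:\fF_{T'}\to N$ be the equivariant homomorphism that sends $x_i$ to $g_\alpha$ when $i$ has colour $(\alpha,m)$. Let $w$ be a word in $R$ or one of the $y_{a_i}$, and put $w(U)=g(w[a]|_{T_U})$. Since $a$ is good, $w(U)\in Z$ for all $U$.

By Lemma \ref{L1} we have $w(U)=\prod_{\emptyset\ne V\subseteq U}z_V$, where $z_V\in C^{|V|}N$. By induction on $|V|$ all the $z_V$ lie in $Z$, and $z_V=1$ for $|V|>n$. Now write $Z$ additively and consider
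$$f(U)=\Big(\big(w(U)\big)_{w\in R},\ \Big(\sum_{i}y_{a_i}(U)\Big)_{\alpha\in I}\Big)\in Z^s\times Z^I,$$
where the sum is over the positions with colour in $\{\alpha\}\times U$. The condition $i\in T_U$ involves one element of $U$. Hence
$$f(U)=\sum_{V\subseteq U,\ 1\le|V|\le n+1}f_V$$
for certain $f_V\in Z^s\times Z^I$.

Take $M$ large in terms of $u,n,s,|Z|$ and $|I|$. By Ramsey's theorem there is a set $U$ with $u$ elements such that, for $V\subseteq U$ and $|V|\le n+1$, the value $f_V$ depends only on $|V|$. For $1\le j\le c+1$ the number $\binom uj=\frac uj\binom{u-1}{j-1}$ is divisible by $e$. Therefore $f(U)=0$.

At least a fraction $2^{-M}$ of the good points $a$ lead to the same $U$. For this $U$ we can identify $T_U$ with $T$, preserving tiers and the colours in $I$. The restrictions of these points to $T_U$ satisfy (i)--(iii). Projecting a subset of a product onto some of the factors does not decrease its density, so our claim follows.

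\subsection*{The local conditions}
Let $\mathcal Y$ be the set of points with distinct entries that satisfy (i) and (ii). For a family $\psi=(\psi_i)_{i\in T}$ of characters of $Z$ put
$$\Sigma(\psi)=\E_a\,1_{\mathcal Y}(a)\prod_{i\in T}\psi_i(\eta_i(a)).$$
The proportion of good points is $|Z|^{-|T|}\sum_\psi\Sigma(\psi)$. The families in which $\psi_i$ depends only on the colour of $i$ contribute $|Z|^{|I|-|T|}$ times the proportion of points satisfying (i)--(iii). This contribution is at least $|Z|^{|I|-|T|}\delta_1$. It remains to prove that
\begin{equation}\label{Egoal}
\Sigma(\psi)=o(1)\quad\text{if $\psi_i\ne\psi_{i'}$ for two positions $i,i'$ of the same colour.}
\end{equation}

For $U\subseteq T$ with $|U|\le n$, the \emph{data of $a_U$} are the values
$$m_V(w[a_V])\quad\text{and}\quad g(w[a_V])\qquad\big(V\subseteq U,\ \ w\in R\text{ or }w=y_{a_i}\text{ with }i\in U\big).$$
A \emph{cell} is a set of points with distinct entries obtained by prescribing the data of $a_U$ for all $|U|\le n$. The number of cells is bounded independently of the system. On points with distinct entries, the indicator function of a cell is a product $\prod_{|U|\le n}\kappa_U(a_U)$ of functions with values in $\{0,1\}$.

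Let $a$ and $a'$ lie in the same cell. Lemma \ref{L2} gives $g(w[a])=g(w[a'])$ for $w\in R$, and
$$\eta_i(a)=\eta_i(a')\prod_{|V|=n,\ i\notin V}g^*\big(m_V(y_{a_i}[a])-m_V(y_{a'_i}[a'])\big).$$
In particular $\mathcal Y$ is a union of cells. For $|W|=n+1$ and $i\in W$, extend the character $\psi_i\circ g^*$ of $L_{W-i}$ to a character $\lambda_{i,W}$ of $M_{W-i}$. Put
$$\Psi_W(a_W)=\prod_{i\in W}\lambda_{i,W}\big(m_{W-i}(y_{a_i}[a_W])\big),$$
with the value $0$ if $a_W$ has a repeated entry. On a cell contained in $\mathcal Y$, the product $\prod_i\psi_i(\eta_i(a))$ equals $\prod_W\Psi_W(a_W)$ up to a constant factor of absolute value $1$.

Fix such a cell and one set $W$, and put $\kappa=\prod_{U\subsetneq W}\kappa_U$. All the factors $\kappa_U$ and $\Psi_{W'}$ with $W'\ne W$ omit a coordinate belonging to $W$. Fixing the coordinates outside $W$ and using \eqref{Ebox}, we see that the contribution of the cell to $\Sigma(\psi)$ has absolute value at most $\|\kappa\Psi_W\|+o(1)$. So \eqref{Egoal} will follow if we find a $W$ with $\|\kappa\Psi_W\|=o(1)$.

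\subsection*{Choice of $W$}
Define a character of $\cT_W$ by $\Lambda_W((\ell_v))=\prod_{v\in W}\psi_v(g^*\ell_v)$. We claim that $\Lambda_W\ne1$ for some $W$ whose positions have distinct tiers.

The group $Z$ is generated by commutators of length $n$ in the $\gamma g_\alpha$. Choose one of them, say $b=[\gamma_1g_{\alpha_1},\dots,\gamma_ng_{\alpha_n}]$, with $\psi_i(b)\ne\psi_{i'}(b)$. Since $h\ge n+2$, we can choose positions $v_1,\dots,v_n$ of colours $\alpha_1,\dots,\alpha_n$ whose tiers differ from each other and from those of $i$ and $i'$. Put $V=\{v_1,\dots,v_n\}$.

By Lemma \ref{L3} there is an element of $\cT_{V\cup\{i\}}$ with $i$-component $[X_{v_1,\gamma_1},\dots,X_{v_n,\gamma_n}]$. Renaming $i$ as $i'$ gives an element of $\cT_{V\cup\{i'\}}$. Because $g(x_i)=g(x_{i'})$, the factors indexed by $V$ in the values of $\Lambda_{V\cup\{i\}}$ and $\Lambda_{V\cup\{i'\}}$ at these elements agree. The remaining factors are $\psi_i(b)$ and $\psi_{i'}(b)$. So one of the two characters is nontrivial, as claimed.

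Fix such a $W$, and let $i_0\in W$ be its position of highest tier. By Lemma \ref{L3} there is a character $\lambda$ of $M_{W-i_0}$, nontrivial on $L_{W-i_0}$, such that $\Lambda_W((\ell_v))=\lambda(\ell_{i_0})$ on $\cT_W$. Put
$$H(a_W)=\lambda\big(m_{W-i_0}(y_{a_{i_0}}[a_W])\big).$$

\subsection*{Reciprocity}
We now compare $\|\kappa\Psi_W\|$ with $\|\kappa H\|$. Let $a^0,a^1\in\prod_{v\in W}P_{j(v)}$ satisfy $a^0_v\ne a^1_v$ for all $v$; this excludes a proportion $o(1)$ of all pairs. Assume that $\kappa(a^\eps)=1$ for all $\eps$, since otherwise the pair contributes to neither norm. Put
$$\ell_v=\sum_{\eps\in\{0,1\}^W}(-1)^{|\eps|}\,m_{W-v}\big(y_{a_v^{\eps_v}}[a^\eps]\big).$$
For $|V|<n$ the value $m_V(y_{a_v^{\eps_v}}[a^\eps])$ does not depend on $\eps$, so $\ell_v\in L_{W-v}$ by Lemma \ref{L2}. We claim that
\begin{equation}\label{Erec}
\Tr\sum_{v\in W}[X_{v,1},\ell_v]=0.
\end{equation}

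Let $B\in\cC$ be the group of elements of $A_W$ with constant term $1$. The subgroup $1+M_W$ is central. Define an equivariant homomorphism $f:\fF_P\to B$ by
$$f(x_{a_v^0,\gamma})=1+X_{v,\gamma},\qquad f(x_{a_v^1,\gamma})=1-X_{v,\gamma}\qquad(v\in W),$$
sending all other letters to $1$. These images have order dividing $e$. The $M_V$-component of $f(w)$ is
$$\sum_{\eps\in\{0,1\}^V}(-1)^{|\eps|}m_V(w[a_V^\eps]).$$
If $w\in R$ and $1\le|V|\le n$, the terms $m_V(w[a_V^\eps])$ are all equal, so the sum vanishes. Hence $f(R)\subseteq1+M_W$.

For the same reason, if $\p=a_v^\nu$ with $\nu\in\{0,1\}$, then
$$f(y_\p)=1+\ell_v^\nu+(\text{terms involving the position }v),$$
where $\ell_v^\nu\in M_{W-v}$ and $\ell_v^0-\ell_v^1=\ell_v$. Multiplication by $X_{v,1}$ on either side kills the terms involving $v$. It follows that $f([x_\p,y_\p])=1+(-1)^\nu[X_{v,1},\ell_v^\nu]$. For the other primes in $P$ this commutator is $1$. Now Prop.~\ref{P1}(b) gives \eqref{Erec}.

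Thus $(\ell_v)\in\cT_W$, and therefore
$$\prod_\eps\Psi_W^\eps(a^\eps)=\Lambda_W((\ell_v))=\lambda(\ell_{i_0})=\prod_\eps H^\eps(a^\eps).$$
This shows that $\|\kappa\Psi_W\|^{2^{n+1}}=\|\kappa H\|^{2^{n+1}}+o(1)$. In the mean defining $\|\kappa H\|^{2^{n+1}}$, fix $a^1$. Apart from $H(a^0)$, the summand is then a product of functions that omit a coordinate of $a^0$. So \eqref{Ebox} gives $\|\kappa H\|^{2^{n+1}}\le\|H\|$.

\subsection*{Cancellation in the highest tier}
Finally we show that $\|H\|=o(1)$. Put $V=W-i_0$ and $j=j(i_0)$. We have
$$\|H\|^{2^{n+1}}=\E_{a_V^0,a_V^1}\Big|\E_{\p\in P_j}\lambda(\Delta(y_\p))\Big|^2,\qquad
\Delta(w)=\sum_{\eps\in\{0,1\}^V}(-1)^{|\eps|}m_V(w[a_V^\eps]).$$
All tiers occurring in $V$ are below $j$, and $n\le c$. So $\Delta(w)$ depends only on the image of $w|_{P_{<j}}$ in $\Phi_j$. By the definition of a system, the inner mean is the mean of $\lambda\circ\Delta$ over $\Phi_j$.

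Choose a bracket $\ell\in L_V$ with $\lambda(\ell)\ne1$, and let $w_0$ be the corresponding commutator in the letters $x_{a_v^0,\gamma}$. If $a_v^0\ne a_v^1$ for all $v\in V$, then $\Delta(ww_0)=\Delta(w)+\ell$ for every $w$. Hence the inner mean is $0$. The remaining pairs have proportion $o(1)$. This proves \eqref{Egoal}, and with it Prop.~\ref{P2}.

\medskip
We can now state the outcome of the construction.

\begin{theorem}\label{T1}
Let $k$ be a number field, $E$ a finite group and $\varphi_0:G_k\to E$ a homomorphism. Let $N$ be a nilpotent normal subgroup of $E$ of class $c$ and exponent $e$, and let $g_1,\dots,g_r$ be nontrivial elements of $N$, with $r\ge1$. Let $S$ be a finite set of places containing the infinite places and those where $\varphi_0$ ramifies, and choose decomposition groups $D_v$ for $v\in S$. Put $t=(c+2)\big(e\,(c+1)!\big)^c$.

Then there are a homomorphism $\varphi:G_k\to E$ and disjoint sets $Q_1,\dots,Q_r$, each consisting of $t$ primes outside $S$, such that
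\begin{enumerate}
\item $\varphi\equiv\varphi_0\bmod N$, and $\varphi=\varphi_0$ on $D_v$ for all $v\in S$;
\item $\varphi$ is unramified outside $S\cup Q$, where $Q=\bigcup Q_\alpha$;
\item $\varphi$ is tame at each $\p\in Q_\alpha$, and $\p$ has a decomposition group $D$, with inertia subgroup $J$, such that $\varphi_0(D)=1$ and $\varphi(D)=\varphi(J)=\la g_\alpha\ra$.
\end{enumerate}
For large $X$, the number of sets $Q$ with $\prod_{\p\in Q}\Nm\p\le X$ that occur in this way is $\gg X/(\log X)^{rt}$.
\end{theorem}

\begin{proof}
Let $K$ be obtained by adjoining $\zeta$ to the fixed field of $\ker\varphi_0$. Then $\Gamma$ acts on $N$ by conjugation through $\varphi_0$. We may enlarge $S$ as in Section 1, since (1) shows that $\varphi$ is unramified at the added places.

Let $a$ be a good point for $T_c([r])$, and let $Q_\alpha$ be the set of its $hu^c=t$ entries of colour $\alpha$. The homomorphism $f(w)=g(w[a])$ kills $R$. For each $\p\in P$ it kills $y_\p$ or $x_\p$, according as $\p$ is an entry of $a$ or not. Let $z$ be the cocycle given by Prop.~\ref{P1}(a). Then $\varphi(\sigma)=z(\sigma)\varphi_0(\sigma)$ is a homomorphism with properties (1)--(3).

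For the last assertion, keep $P_1,\dots,P_{h-1}$ fixed and large, and choose $P_h$ as in Lemma \ref{L4}. There are $t_0=ru^c$ positions of tier $h$. By Prop.~\ref{P2} there are $\gg(Y/\log Y)^{t_0}$ good points. Each has $\prod_{\p\in Q}\Nm\p\ll Y^{t_0}$, and at most $(rt)!$ of them give the same $Q$. Take for $Y$ a small constant multiple of $X^{1/t_0}$.
\end{proof}

If $\varphi_0$ is onto modulo $N$ and the $g_\alpha$ generate $N$, then $\varphi$ is onto. Thus Theorem \ref{T1} contains Shafarevich's theorem on split embedding problems with nilpotent kernel. The number $rt$ of new primes does not depend on $k$, $S$ or $\varphi_0$.

We note a consequence for Malle's conjecture. Lower bounds of this kind were obtained by Kl\"uners and Malle \cite{KM} from central subgroups, and by Alberts \cite{Al} from abelian normal subgroups.

\begin{cor}
Let $G\subseteq S_n$ be a transitive group that is a Galois group over $k$, for instance a solvable one. Let $g\ne1$ lie in the Fitting subgroup of $G$, and let $\ind g$ be $n$ minus the number of its cycles. Then $k$ has at least $X^{1/\ind g-o(1)}$ extensions of degree $n$ with group $G$ and discriminant of norm at most $X$.
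\end{cor}

\begin{proof}
Apply Theorem \ref{T1} with a surjective $\varphi_0$, with $r=1$ and $g_1=g$. Take $S$ so large that the $\varphi_0(D_v)$ generate $G$. Then $\varphi$ is onto, and the discriminant is a fixed ideal times $\prod_{\p\in Q}\p^{\ind g}$.
\end{proof}

\section{Unramified Solvable Extensions}

We say that there are \emph{many} cyclic extensions of $k$ of a certain kind if, for some $A$ and all large $X$, the number of those whose conductor has norm at most $X$ is $\gg X/(\log X)^A$. The next proposition adds a $p$-layer to an extension and absorbs the new ramification in a base change of degree $p$.

\begin{prop}\label{P3}
Let $G=NH$ be a finite group, where $N$ is a normal $p$-subgroup and $H$ is a subgroup. Let $d=pd_0$ divide $d'$. Let $\chi_0:G_k\to\Z/d'$ be a homomorphism which is onto modulo $d_0$, and let $F_0$ be the field cut out by $\chi_0\bmod d_0$. Let $\rho_0:G_{F_0}\to H$ be a surjection. Let $S$ be a finite set of places of $k$ containing the infinite places and all those above which $\chi_0$ or $\rho_0$ ramifies.

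Then there are many cyclic extensions $F/k$ of degree $d$, containing $F_0$, with the following properties.
\begin{enumerate}
\item $F$ is cut out by $\chi\bmod d$ for a homomorphism $\chi:G_k\to\Z/d'$ that agrees with $\chi_0$ on the decomposition groups at $S$.
\item There is a surjection $\rho:G_F\to G$ with $\rho\equiv\rho_0\bmod N$ which is unramified outside $S$.
\item Let $J\subseteq G_F$ be a subgroup of a decomposition group at a place above $S$. If $\rho_0$ kills all $G_k$-conjugates of $J$, then $\rho(J)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
We work in the group $\Map(\Z/d,G)\rtimes\Z/d'$, with multiplication
$$(f,a)(f',a')=\big(x\mapsto f(x)f'(x+a),\ a+a'\big).$$
The elements $(1,a)$ with $a\equiv0\bmod d$ form a central subgroup $Z_0$. For $x\in\Z/d_0$ choose $s_x\in G_k$ with $\chi_0(s_x)\equiv x\bmod d_0$, taking $s_0=1$. Put
$$f_\sigma(x)=\rho_0\big(s_x\,\sigma\,s_{x+\chi_0(\sigma)}^{-1}\big),$$
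and regard $f_\sigma$ as a function of period $d_0$ on $\Z/d$. Then $\varphi_0(\sigma)=(f_\sigma,\chi_0(\sigma))$ is a homomorphism, unramified outside $S$.

Choose $b\in\Z/d'$ of $p$-power order whose image in $\Z/d$ has order $p$, and put $\beta=(1,b)$. Since $b\equiv0\bmod d_0$, the element $\beta$ commutes with $\varphi_0(G_k)$. So $\varphi_0(G_k)$ normalizes the $p$-group $\widetilde N=\Map(\Z/d,N)\la\beta\ra$. Apply Theorem \ref{T1} to the normal subgroup $\widetilde N$ of $E=\widetilde N\varphi_0(G_k)$ and to the list of all elements $\nu\beta\nu^{-1}$ with $\nu\in\Map(\Z/d,N)$.

Let $\chi$ be the second component of the resulting $\varphi$. We have $\chi\equiv\chi_0\bmod d_0$, and $b$ is a value of $\chi$. So $\chi$ is onto modulo $d$ and defines a field $F\supset F_0$ satisfying (1). For $\sigma\in G_F$ let $\rho(\sigma)$ be the value at $0$ of the first component of $\varphi(\sigma)$. This defines a homomorphism, and $\rho\equiv\rho_0\bmod N$ because $f_\sigma$ has period $d_0$.

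The image of $\varphi$ contains all the elements
$$\nu\beta\nu^{-1}\beta^{-1}=\big(x\mapsto\nu(x)\nu(x+b)^{-1},\,0\big).$$
Taking $\nu$ supported at $0$, we see that $\rho(G_F)\supseteq N$. By Theorem \ref{T1}(3) there is a $\sigma_1$ with $\varphi(\sigma_1)=\beta$ and $\varphi_0(\sigma_1)=1$. It generates $G_{F_0}/G_F$ and is killed by $\rho_0$. Hence $\rho_0(G_F)=H$, and $\rho$ is onto.

At a prime of $Q$, the image of an inertia group is generated by a conjugate of $\beta$. Its intersection with $\varphi(G_F)$ is therefore $\la\beta^p\ra\subseteq Z_0$. So $\rho$ is unramified above $Q$, which proves (2).

In (3), some conjugate $J_0$ of $J$ lies in one of the $D_v$. For $\sigma\in J_0$ we have $\varphi(\sigma)=\varphi_0(\sigma)$ and $f_\sigma(x)=\rho_0(s_x\sigma s_x^{-1})=1$. Thus $\varphi(J_0)\subseteq Z_0$. It follows that $\varphi(J)\subseteq Z_0$ and $\rho(J)=1$.

Finally, the conductor of $F/k$ is a fixed ideal supported on $S$ times $\prod_{\p\in Q}\p$. So Theorem \ref{T1} yields many fields $F$.
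\end{proof}

Taking $d=d'=p$ and $\chi_0=0$ we find:

\begin{cor}
Let $L/k$ be a finite Galois extension whose group $H$ acts on a finite $p$-group $N$. Then there are many cyclic extensions $F/k$ of degree $p$, linearly disjoint from $L$, such that $LF/F$ embeds in an $(N\rtimes H)$-extension $M/F$ with $M/LF$ unramified everywhere.
\end{cor}

A finite group $G$ has \emph{type} $(p_1,\dots,p_r)$ if it has normal subgroups $G=G_0\supseteq G_1\supseteq\dots\supseteq G_r=1$ such that $G_{i-1}/G_i$ is a $p_i$-group. Trivial factors are allowed. Every solvable group has such a type. The following lemma is standard.

\begin{lemma}\label{L5}
Let $A$ be a normal subgroup of a finite group $H$, contained in its Frattini subgroup. If $H/A$ has type $(p_1,\dots,p_r)$, then so has $H$.
\end{lemma}

\begin{proof}
If $r=0$, then $H=A$ is trivial. Otherwise let $B/A$ be the term with index $r-1$ in the series of $H/A$, and let $B_1$ be a Sylow $p_r$-subgroup of $B$. Then $B=AB_1$, and the Frattini argument gives $H=A\,N_H(B_1)$. So $B_1$ is normal in $H$. Now $B/B_1$ lies in the Frattini subgroup of $H/B_1$, and by induction $H/B_1$ has type $(p_1,\dots,p_{r-1})$.
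\end{proof}

\begin{theorem}\label{T2}
Let $G$ be a finite solvable group of type $(p_1,\dots,p_r)$, with $r\ge1$. Let $k$ be a number field and $S$ a finite set of places of $k$. Then there are many cyclic extensions $F/k$ of degree $d=p_1\cdots p_r$ that admit a Galois extension $M/F$ with group $G$, unramified at all finite and infinite places. We may require that all places of $S$ split completely in $M$.
\end{theorem}

\begin{proof}
We may assume that $S$ contains the infinite places. We prove a little more by induction on $r$: for any given multiple $d'$ of $d$, we can take $F$ to be cut out by $\chi\bmod d$, where $\chi:G_k\to\Z/d'$ is trivial on the decomposition groups at $S$. The induction starts at $r=0$ with $M=F=k$ and $\chi=0$.

Put $N=G_{r-1}$, and let $H$ be minimal among the subgroups with $G=NH$. Then $H\cap N$ lies in the Frattini subgroup of $H$, and $H/(H\cap N)\simeq G/N$. By Lemma \ref{L5}, $H$ has type $(p_1,\dots,p_{r-1})$. The induction hypothesis provides $\chi_0:G_k\to\Z/d'$ and a surjection $\rho_0:G_{F_0}\to H$ that is unramified everywhere and trivial on the decomposition groups above $S$.

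Apply Prop.~\ref{P3} with $p=p_r$, after adding to $S$ the primes where $\chi_0$ ramifies. By (2) and (3), $\rho$ kills all inertia groups of $G_F$, as well as the decomposition groups above the original set $S$. By (1), $\chi$ has the required local behaviour.
\end{proof}

Let $\rad n$ denote the product of the primes dividing $n$. We can refine the Fitting series of a solvable group by Sylow subgroups, and a supersolvable group has a Sylow tower. Hence:

\begin{cor}
A finite solvable group $G\ne1$ of Fitting length $l$ is the Galois group of an everywhere unramified extension of infinitely many totally real cyclic number fields of degree dividing $(\rad|G|)^l$. If $G$ is supersolvable, the degree can be taken to be $\rad|G|$.
\end{cor}

\section{Unramified Extensions of Quadratic Number Fields}

Over quadratic fields, Prop.~\ref{P3} also applies to groups that are not solvable.

\begin{theorem}\label{T3}
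Let $G=NH$ be a finite group, where $N$ is a normal $2$-subgroup. Assume that $H\simeq\Gal(L/\Q)$ for a tame extension $L/\Q$ with all ramification indices at most $2$. Then many imaginary and many real quadratic fields have a $G$-extension unramified at all finite primes. If $L$ is totally real, the extensions of the real fields can be taken totally real.
\end{theorem}

\begin{proof}
The primes ramified in $L$ are odd. Let $\chi_0$ be the character of a quadratic field of the desired signature in which all of them ramify. Apply Prop.~\ref{P3} with $k=\Q$, $d=d'=2$ and $\rho_0:G_\Q\to\Gal(L/\Q)$. By (1), $F$ has the desired signature and is ramified wherever $L$ is. The absolute inertia group at an odd prime has only one open subgroup of index $2$. So $\rho_0$ kills all inertia groups of $G_F$ at finite primes. Our claims now follow from (2) and (3).
\end{proof}

The case $H=1$ covers all $2$-groups. Kedlaya \cite{Ke} constructed totally real $S_n$-fields with squarefree discriminant, and their normal closures may serve as $L$. Moreover, the subgroup $S_3$ of $\GL_2(\Z)$ maps onto $\GL_2(\Z/2)$. We obtain:

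\begin{cor}
Each of the following groups is the Galois group of an everywhere unramified extension of many real and many imaginary quadratic fields: every finite $2$-group, every semidirect product $N\rtimes S_n$ with $N$ a finite $2$-group, and $\GL_2(\Z/2^n)$ for every $n$.
\end{cor}

We end with the extensions that are normal over $\Q$. The necessary condition in \cite[Cor.~1]{Le} was used there to show that an unramified quaternion extension of this kind has group $D_4\curlyvee C_4$ over $\Q$. For $2$-groups it is the only condition.

\begin{cor}
Let $G$ be a subgroup of index $2$ in a finite $2$-group $E$. There is an $E$-extension $M/\Q$ that is unramified at all finite primes over the fixed field $F$ of $G$ if and only if $E$ is generated by involutions outside $G$. In that case $F$ can be chosen real or imaginary.
\end{cor}

\begin{proof}
The condition is necessary because the inertia groups generate $E$ and meet $G$ trivially. Conversely, let $g_1,\dots,g_r$ be the involutions outside $G$, and apply Theorem \ref{T1} with $N=E$. Take $\varphi_0=1$ to get a real field. To get an imaginary one, take the character of $\Q(\sqrt{-3}\,)$ with values in $\la g_1\ra$. Then $\varphi$ is onto, and every nontrivial inertia group is generated by an involution outside $G$.
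\end{proof}

\end{document}
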